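# Sharp Signal Thresholds for Sparse Learning: Statistical Error and Algorithmic Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** How strong must the nonzero coefficients of a sparse model be before they can be estimated as well as if their positions were known? Fan, Liu, Sun and Zhang showed that a large multiple of $\sqrt{\log d/n}$ suffices for their I-LAMM algorithm under a sparse eigenvalue condition. We determine the answer under the same type of condition, including the constant. Let $\rho$ be the lower sparse eigenvalue and $\lambda_*=\sigma\sqrt{2\log(d/s)/n}$. Above $\lambda_*/\rho$, an accelerated one-loop algorithm attains the oracle rate for general convex losses and converges linearly from its first step. For linear regression with polynomial sparsity, we prove that below $\lambda_*/\rho$ every first-order method needs polynomially many gradient evaluations merely to correlate with the truth. This lower bound is unconditional. It extends to all polynomial-time algorithms under a hardness hypothesis for negatively spiked sparse PCA. With unlimited computation, the threshold is exactly $\lambda_*/\sqrt\rho$.

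## 1. Introduction

A vector $\beta^*\in\mathbb R^d$ with $s$ nonzero entries is commonly estimated from $n$ observations by solving

$$\min_{\beta\in\mathbb R^d}\ \{\mathcal L(\beta)+\mathcal R_\lambda(\beta)\},\tag{1.1}$$

where $\mathcal L$ is a convex loss and $\mathcal R_\lambda$ is a penalty. Folded concave penalties [8, 28] leave large coefficients unshrunk. They can therefore reach the oracle rate $\sqrt{s/n}$, at the price of nonconvexity.

Fan, Liu, Sun and Zhang [9] proved this rate for a computable estimator and a general loss, assuming localized sparse eigenvalues in an interval $[\rho,\phi]$. Their main theorem gives the oracle rate only when the nonzero coefficients exceed $144\|\nabla\mathcal L(\beta^*)\|_\infty/\rho$. Their first stage converges sublinearly, with an iteration bound proportional to $n/\log d$.

Other work improves parts of this result. Path-following methods converge linearly [27, 30], and an accelerated version is known for the Lasso [18]. For least squares, Feng and Zhang [10] obtain the squared error $\sigma^2\{s+s_1\log(d/s)\}/n$ under a restricted eigenvalue condition, where $s_1$ counts the weak coefficients. Ndaoud [20, 21] finds the exact signal threshold

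$$\lambda_*=\sigma\sqrt{2\log(d/s)/n}$$

for designs whose restricted isometry constant tends to zero.

For correlated designs, a gap remains. Concave penalties need signals of order $1/\rho$, whereas exhaustive search needs only order $1/\sqrt\rho$ [26, 11]. Pathak and Ma [24] attain the better dependence efficiently when the entire Gram matrix is bounded below, which forces $n\ge d$.

Existing hardness results do not settle this gap. The bound of [29] concerns prediction by estimators with sparse output. It loses a power of $s$, so it is silent for fixed $\rho$; see [11] for its use in variable selection. The bounds of [6, 15] concern prediction with nearly degenerate designs, and [17] concerns the sparsity of approximate minimizers.

We show that there are two thresholds,

$$a_{\rm stat}=\lambda_*/\sqrt\rho\qquad\text{and}\qquad a_{\rm comp}=\lambda_*/\rho.\tag{1.2}$$

For Gaussian linear regression with polynomial sparsity and sparse eigenvalues of order a large multiple of $s$, the worst-case behavior is as follows.

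| Smallest nonzero coefficient | Outcome |
|---|---|
| below $a_{\rm stat}$ | No estimator correlates with $\beta^*$. |
| between $a_{\rm stat}$ and $a_{\rm comp}$ | The oracle rate is attainable, but any correlation with $\beta^*$ costs $d^{c}$ gradient evaluations. |
| above $a_{\rm comp}$ | Logarithmically many gradient evaluations give the oracle estimator, up to a negligible error. |

The paper has three main results.

- Theorem 4.1 strengthens the main theorem of [9]. It lowers the required signal to $(1+\varepsilon)a_{\rm comp}$, replaces the sup-norm condition on the score by an $\ell_2$ condition, and converges at the accelerated rate $\sqrt{\phi/\rho}$. For least squares, the sufficiency of a signal near $\lambda/\rho$ is implicit in [28, 10]. Here it comes with general losses, localization and acceleration.
- Theorem 4.5 proves that $a_{\rm comp}$ cannot be lowered by any constant factor.
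- Theorem 4.3 identifies $a_{\rm stat}$ for every $\rho\in(0,1)$.

Section 2 gives the algorithm, and Section 3 discusses consequences for existing methods. Section 4 states the results, Section 5 gives the main arguments, and Section 6 concludes. The remaining proofs are in the appendices.

**Notation.** We write $\|\cdot\|$ for the Euclidean norm, $x_+=\max(x,0)$, and $\mathbf 1_S$ for the indicator vector of $S$. Scalar operations act on vectors entrywise. We put $\ell=\log(d/s)$, $\kappa=\phi/\rho$, and $D_f(\beta,\beta')=f(\beta)-f(\beta')-\langle\nabla f(\beta'),\beta-\beta'\rangle$.

## 2. Methodology

*2.1. Tightening during contraction.* Fix $\lambda>0$ and $\delta\in(0,1/2]$, and define

$$\mathcal H(\beta)=\sum_j\int_0^{|\beta_j|}\min\{(1-\delta)\rho t,\lambda\}\,dt,\qquad f=\mathcal L-\mathcal H .$$

Then $\lambda\|\beta\|_1-\mathcal H(\beta)$ is the minimax concave penalty [28], with concavity just below $\rho$. As in [28, 19], this keeps $f$ convex in sparse directions.

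We combine an accelerated proximal step [22, 2] with a decreasing penalty level [27, 18]. Put $\mu=\delta\rho/2$ and $\alpha=\frac12\sqrt{\delta/\kappa}$. Starting from $z_0=\beta_0$, iterate

$$\begin{aligned}
\lambda_t&=\lambda+(1-\alpha/4)^t(\lambda_0-\lambda),\\
x_t&=(\beta_t+\alpha z_t)/(1+\alpha),\qquad w_t=(1-\alpha)z_t+\alpha x_t,\\
z_{t+1}&=\operatorname*{argmin}_u\Big\{\langle\nabla f(x_t),u\rangle+\lambda_t\|u\|_1+\frac{\mu}{2\alpha}\|u-w_t\|^2\Big\},\\
\beta_{t+1}&=(1-\alpha)\beta_t+\alpha z_{t+1}.
\end{aligned}\tag{2.1}$$

Each step costs one gradient and one soft-thresholding.

*2.2. Initialization.* We require

$$\lambda_0\ge2\lambda,\qquad \|\nabla\mathcal L(\beta_0)+\lambda_0g\|_\infty\le\lambda_0/4\quad\text{for some }g\in\partial\|\beta_0\|_1.\tag{2.2}$$

The *cold start* $\beta_0=0$, $\lambda_0=\max\{2\lambda,\|\nabla\mathcal L(0)\|_\infty\}$ always satisfies (2.2). So does the *warm start* given by the first stage of I-LAMM at level $\lambda_0=2\lambda$.

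## 3. New Insights into Existing Methods

*3.1. Folded concave regularization.* A penalty with initial slope $\lambda$ and concavity at most $\rho$ cannot become flat before $\lambda/\rho$. This may look like an artifact of insisting on convexity, but Theorem 4.5 shows that it is not. If $\beta^*$ is an eigenvector of the design covariance with eigenvalue $\rho$, the gradient at the origin sees only $\rho\beta^*$. Below $a_{\rm comp}$ this is hidden by the noise, and finding the eigenvector from the design is itself hard.

*3.2. The Lasso.* When the order of the sparse eigenvalue condition is much larger than $s$, the Lasso has error at most $(1+\varepsilon)a_{\rm comp}\sqrt s$ for every $s$-sparse vector (Appendix A.4). It is statistically suboptimal [24], and Theorem 4.3 shows that the minimax error is $(1+o(1))a_{\rm stat}\sqrt s$. However, Theorem 4.5 with $\zeta=\xi$ shows that the algorithms covered there cannot improve the Lasso's worst-case error by any constant factor.

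## 4. Theoretical Results

*4.1. Localized eigenvalues and assumptions.* Let $\bar\beta$ be a target vector supported on a set $S$ with $|S|\le s$. It may be $\beta^*$ or the oracle estimator $\widehat\beta^\circ$, which minimizes $\mathcal L$ over vectors supported on $\operatorname{supp}(\beta^*)$.

**Assumption 4.1.** The loss is convex and continuously differentiable. On the ball $\|\beta-\bar\beta\|\le r$ it is twice differentiable, and

$$\rho\|u\|^2\le u^\top\nabla^2\mathcal L(\beta)u\le\phi\|u\|^2\qquad\text{whenever }\|u\|_0\le m .$$

For $\bar\beta=\beta^*$ and $m$ a large multiple of $\kappa s$, this is the condition used in [9], up to absolute constants. We do not use their additional Lipschitz condition on the full gradient.

The *linear model* is $y=X\beta^*+e$ with $e\sim\mathcal N(0,\sigma^2I_n)$ and $\mathcal L(\beta)=\|y-X\beta\|^2/(2n)$. Let $\mathcal X(m)$ be the set of designs that satisfy Assumption 4.1 (with $r=\infty$) and have all column norms at most $\sqrt n$. Put

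$$\Theta(a)=\{\beta:\|\beta\|_0\le s,\ |\beta_j|\ge a\text{ whenever }\beta_j\ne0\}.$$

In asymptotic statements, $\rho,\varepsilon\in(0,1)$ and $\phi\ge1$ are fixed and $d/s\to\infty$.

We say that an estimator *fails at level $a$* if there are $X\in\mathcal X(m)$ and $\beta^*\in\Theta(a)$, with $\|\beta^*\|=a\sqrt s$, for which the cosine between $\widehat\beta$ and $\beta^*$ tends to zero in probability. Failure implies $\|\widehat\beta-\beta^*\|\ge(1-o_P(1))a\sqrt s$.

*4.2. Statistical theory.* Our first result is deterministic. Define

$$\Delta=\underbrace{\|\nabla\mathcal L(\bar\beta)_S\|}_{\text{oracle error}}+\underbrace{\big\|(\lambda-(1-\delta)\rho|\bar\beta_S|)_+\big\|}_{\text{weak coefficients}}+\underbrace{\big\|(|\nabla\mathcal L(\bar\beta)_{S^c}|-(1-\delta)\lambda)_+\big\|}_{\text{excess noise}} .$$

**Theorem 4.1** (Accelerated contraction). *Suppose that (2.2) and Assumption 4.1 hold, with $m\ge1+10^7\delta^{-3}\kappa s$ and $r\ge240\lambda_0\sqrt s/(\delta\rho)$. If $\Delta\le2\lambda\sqrt s$, then for every $t\ge0$,*

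$$\|\beta_t-\bar\beta\|\le\frac{60}{\delta\rho}\Big\{\Delta+\Big(1-\frac18\sqrt{\delta/\kappa}\Big)^t\lambda_0\sqrt s\Big\}.$$

The condition $\|\nabla\mathcal L(\beta^*)\|_\infty\le\lambda/4$ of [9] implies $\Delta\le2\lambda\sqrt s$ at $\bar\beta=\beta^*$ and removes the excess noise. With the warm start, the radius needed is of order $\lambda\sqrt s/\rho$, as in [9]. If $\Delta=0$ at $\bar\beta=\widehat\beta^\circ$, the iterates converge linearly to the oracle estimator.

**Corollary 4.2** (Oracle rate above $a_{\rm comp}$). *Take $\delta=\varepsilon/8$, $\lambda=\lambda_*/(1-\delta)$, $m$ as in Theorem 4.1, and $t\ge16\sqrt{\kappa/\delta}\,\log(\lambda_0\sqrt n/\sigma)$. Let $\|\beta^*\|_0\le s$, and let $s_1$ count the $j$ with $0<|\beta_j^*|<(1+\varepsilon)a_{\rm comp}$. For an absolute constant $C$, the following hold.*

*(a) Suppose the conditions of Theorem 4.1 on $\mathcal L$, $r$ and the start hold at $\bar\beta=\beta^*$ with probability tending to one. If each coordinate of $\nabla\mathcal L(\beta^*)$ is sub-Gaussian with variance proxy $\sigma^2/n$, then*

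$$\|\beta_t-\beta^*\|\le C\varepsilon^{-1}a_{\rm comp}\sqrt{s_1}+O_P(\sigma\sqrt{s/n}).$$

*(b) In the linear model with $X\in\mathcal X(m)$ and the cold start,*

$$\|\beta_t-\widehat\beta^\circ\|\le C\varepsilon^{-1}a_{\rm comp}\sqrt{s_1}+o_P(\sigma\sqrt{s/n}).$$

*This remains true for independent sub-Gaussian errors with variance proxy $\sigma^2$.*

With unlimited computation, weaker signals suffice.

**Theorem 4.3** (The statistical threshold). *Consider the linear model.*

*(a) For every $X\in\mathcal X(2s)$ and all large $d/s$, with $C$ absolute,*

$$\inf_{\widehat\beta}\ \sup_{\beta^*\in\Theta((1+\varepsilon)a_{\rm stat})}\mathbb E\|\widehat\beta-\beta^*\|^2\le\frac{C\sigma^2s}{\varepsilon\rho^2n}.$$

*Over all $s$-sparse vectors, the minimax risk is at most $(1+o(1))\,s\,a_{\rm stat}^2$.*

*(b) If $m\ge2s$ and $n/(m\log d)\to\infty$, every estimator fails at level $(1-\varepsilon)a_{\rm stat}$.*

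*4.3. Computational theory.* A *$T$-query algorithm* knows $y$ and the parameters of the classes above. It accesses $X$ only through $T$ adaptively chosen products $Xu$ or $X^\top w$. It may be randomized, and its other computations are unrestricted. A gradient costs two products, so this covers (2.1), I-LAMM, iterative thresholding and message passing.

To treat general algorithms, we need a reference problem. Let

$$C_{S,\gamma}=(I+\gamma\mathbf 1_S\mathbf 1_S^\top)^{-1}.$$

In the *spike problem* $(N,k,n,\gamma)$, the set $S$ is a uniform $k$-subset of $\{1,\dots,N\}$. We observe a *spiked matrix* $W\in\mathbb R^{n\times N}$ with independent $\mathcal N(0,C_{S,\gamma})$ rows, and seek a unit vector $\widehat u$ correlated with $v=\mathbf 1_S/\sqrt k$. A sequence of such problems is *admissible* if $N\to\infty$, $0<\gamma k=O(1)$, and, for some constant $c>0$,

$$k\le n\le N^{-c}\min\{N,k^2\}.\tag{4.1}$$

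**Hypothesis 4.4.** Along admissible sequences, every polynomial-time algorithm has $\langle\widehat u,v\rangle\to0$ in probability. Algorithms may be nonuniform, and time counts operations on real numbers.

Negative spikes are used as a source of hardness in [4, 6, 15], and (4.1) is the conjectured hard regime in [6]. Our version concerns recovery of a nonnegative spike. We do not claim that it follows from the detection versions in those papers. Proposition 5.6 proves its analogue for query algorithms.

**Theorem 4.5** (The computational threshold). *Consider the linear model with $s=d^{\xi+o(1)}$ and $2s\le m=d^{\zeta+o(1)}$, where $0<\xi\le\zeta<\min\{2\xi,1\}$. Suppose $n/(m\log d)\to\infty$, and put*

$$a=(1-\varepsilon)\Big(1-\sqrt{\tfrac{\zeta-\xi}{1-\xi}}\Big)a_{\rm comp}.$$

*(a) There is $c>0$ such that every $d^c$-query algorithm fails at level $a$.*

*(b) If Hypothesis 4.4 holds and $n\le d^{O(1)}$, every polynomial-time algorithm fails at level $a$.*

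When $m=s\,d^{o(1)}$, which includes the setting of [9], we have $a=(1-\varepsilon)a_{\rm comp}$. This matches Corollary 4.2. For larger $m$, the dependence on $1/\rho$ persists until $m$ is about $\min\{s^2,d\}$.

**Remark 4.6.** The restriction $\zeta<2\xi$ in (b) is needed. If $m/(s^2\log d)\to\infty$, thresholding the debiased Lasso of [13] attains the oracle rate above $a_{\rm stat}$. See Appendix A.4.

## 5. Proof Strategy for Main Results

*5.1. Statistical results.* Put $\tau=\phi/(m-1)$. The first lemma is Maurey's sampling argument, in the form used in [23].

**Lemma 5.1.** *Under Assumption 4.1, for $\beta,\beta'$ in the ball and $h=\beta-\beta'$,*

$$\rho\|h\|^2-\tau\|h\|_1^2\le2D_{\mathcal L}(\beta,\beta')\le\phi\|h\|^2+\tau\|h\|_1^2 .$$

Now assume the conditions of Theorem 4.1, so that $\tau s\le10^{-7}\delta^3\rho$. Write $|h|_\circ=\|h_{S^c}\|_1$. Since $0\le D_{\mathcal H}\le(1-\delta)\rho\|h\|^2/2$ and $\|h\|_1^2\le2s\|h\|^2+2|h|_\circ^2$, on the ball we have

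$$\tfrac\mu2\|h\|^2-\tau|h|_\circ^2\le D_f(\beta,\beta')\le\phi\|h\|^2+\tau|h|_\circ^2.\tag{5.1}$$

We do not need the iterates to be sparse. Instead, we add their mass outside $S$ to the usual potential for accelerated methods. Let $\nu_t=\delta\lambda_t$ and $\Delta_t=\Delta+(\lambda_t-\lambda)\sqrt s$, so that $0<\Delta_t\le2\lambda_t\sqrt s$. Define

$$\Phi_t(\beta,z)=D_f(\beta,\bar\beta)+\tfrac\mu2\|z-\bar\beta\|^2+\tfrac{\nu_t}4\big(|\beta|_\circ+\alpha|z|_\circ\big).$$

Call $(\beta,z)$ *$t$-regular* if

$$\|\beta-\bar\beta\|\le r,\qquad \tau|\beta|_\circ\le\nu_t/20,\qquad \Phi_t(\beta,z)\le450\Delta_t^2/\mu .$$

**Lemma 5.2.** *The pair $(\beta_t,z_t)$ is $t$-regular for every $t$.*

*Proof of Theorem 4.1.* By (5.1), every $t$-regular pair satisfies

$$\Phi_t\ge\tfrac\mu2\big(\|\beta-\bar\beta\|^2+\|z-\bar\beta\|^2\big)+\tfrac{\nu_t}5\big(|\beta|_\circ+\alpha|z|_\circ\big).\tag{5.2}$$

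Using $\Delta_t\le2\lambda_t\sqrt s$ and the bound on $\tau s$, it therefore also satisfies

$$\max\{\|\beta-\bar\beta\|,\|z-\bar\beta\|\}\le30\Delta_t/\mu,\qquad \tau\big(|\beta|_\circ+\alpha|z|_\circ\big)\le\nu_t/200.\tag{5.3}$$

Apply the first inequality to the pair in Lemma 5.2. ∎

For Theorem 4.3, we compare regression with the Gaussian sequence model. Let $\vartheta$ have a finitely supported prior on $s$-sparse vectors. Let $B$ satisfy $\|Bh\|\ge\|h\|$ for all $2s$-sparse $h$. With independent standard Gaussian vectors $z,z'$, put

$$Y_p=\sqrt p\,B\vartheta+z,\qquad Y'_q=\sqrt q\,\vartheta+z',\qquad I(p,q)=I(\vartheta;Y_p,Y'_q),$$

where $I$ is mutual information.

**Lemma 5.3.** *For $0<p<1$, the Bayes risk $\mathfrak R=\mathbb E\|\vartheta-\mathbb E[\vartheta\mid Y_1]\|^2$ satisfies*

$$\tfrac12(1-p)\,\mathfrak R\le I(1,0)-I(p,0)\le I(1,0)-I(0,p).$$

The second inequality is a case of the entropic Kneser–Poulsen theorem of Aishwarya and Li [1]. Appendix A.3 gives a direct proof. It then shows that the right side is $O(s)$ above $a_{\rm stat}$, whatever the prior.

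*5.2. Computational results.* We use a design whose weakest direction is $\beta^*$. The response acts as a noisy hint about $S$, and the next two lemmas remove this hint. The first is in the spirit of the rejection kernels of [5].

**Lemma 5.4** (Thinning). *Let $S$ be a uniform $k$-subset of $\{1,\dots,N\}$ and $g\sim\mathcal N(\omega\mathbf 1_S,I)$, with $\omega\ge0$. For $t>0$, put*

$$q=\mathbb P(\mathcal N(0,1)>t)\le e^{-t^2/2},\qquad p=(1-q)e^{t^2/2-(\omega+t)^2/2}.$$

*Let $U$ contain each element of $S$ independently with probability $q$. Let $A$ consist of $S\setminus U$ together with each element of $S^c$ independently with probability $p$. Then $g$ can be generated from $(U,A)$ and independent randomness. Given $(U,A,g)$, the set $S\setminus U$ is a uniform subset of $A$ of size $k-|U|$.*

**Lemma 5.5** (Rotation). *Fix $h\in\mathbb R^n$ and a $k$-set $S$. Let $Z$ have independent rows $\mathcal N(h_i\mathbf 1_S,C_{S,\gamma})$. There is an orthogonal $O$, depending only on $h$, such that the density of $OZ$ is at most $\sqrt{1+\gamma k}$ times that of the following matrix. Its first row is $\mathcal N(\|h\|\mathbf 1_S,I)$, and its other rows are independent $\mathcal N(0,C_{S,\gamma})$.*

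**Proposition 5.6.** *Along a sequence satisfying (4.1) and $\gamma k=O(1)$, with $N\to\infty$, every algorithm using at most $N^{c/10}$ products with $W$ or $W^\top$ has $\langle\widehat u,v\rangle\to0$ in probability.*

*Proof of Theorem 4.5.* Take $\sigma=1$. Choose $\rho_1\in(\rho,1)$ with $(1-\varepsilon)\rho_1<\rho$, and $\chi\in(0,1)$ with $\chi^2\rho_1>\rho$. Put $n_0=\min\{n,\lceil m\log^2d\rceil\}$.

Draw $(S,Z)$ from the spike problem $(d,s,n_0,\gamma_0)$, where $1+\gamma_0s=1/\rho_1$. Set $\beta^*=a\mathbf 1_S$, and let $X$ be $\chi\sqrt{n/n_0}\,Z$ with $n-n_0$ zero rows appended. The covariance $C_{S,\gamma_0}$ has eigenvalues $\rho_1$ and $1$. Gaussian concentration and a union bound over supports give

$$\sup_{0<\|u\|_0\le m}\Big|\frac{\|Zu\|^2}{n_0\,u^\top C_{S,\gamma_0}u}-1\Big|=O_P\Big(\sqrt{m\log d/n_0}\Big)=o_P(1).$$

Thus $X\in\mathcal X(m)$ with probability tending to one. It suffices to show that the cosine tends to zero under this random construction, since averaging then supplies fixed pairs $(X,\beta^*)$.

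*Step 1: condition on the response.* The last $n-n_0$ responses are pure noise. The others form the vector $y=bZ\mathbf 1_S+e$, where $b=\chi a\sqrt{n/n_0}$ and $b^2s\to0$. This vector is independent of $S$, and its entries are independent $\mathcal N(0,1+\rho_1b^2s)$.

Complete the square in the joint density. Given $(y,S)$, the rows of $Z$ are independent $\mathcal N(h_i\mathbf 1_S,C_{S,\gamma})$, with

$$\gamma=\gamma_0+b^2,\qquad h=by/(1+\gamma s).$$

In particular, $\gamma s=O(1)$, and $\omega_1=\|h\|\le\rho_1a\sqrt n$ with probability tending to one.

By Lemma 5.5, we may replace the rotated $Z$ by a hint $g_1\sim\mathcal N(\omega_1\mathbf 1_S,I)$ and a spiked matrix $W_1$ with $n_0-1$ rows. Every probability under the original law is at most a constant times its value under the new law.

*Step 2: thin the hint.* Apply Lemma 5.4 with $t_1=\sqrt{2\log(n_0/s)}$, obtaining $U$ and $A$. Then $\mathbb E|U|\le s^2/n_0=o(s)$. By the choice of $a$ and $\rho_1$, there is $c_1>0$ such that

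$$(\omega_1+t_1)^2/2\le(1-\xi-3c_1)\log d .$$

Hence $pd\ge n_0d^{3c_1-o(1)}$, and $|A|\ge n_0d^{2c_1}$ with probability tending to one. Put $S'=S\setminus U$ and $k=|S'|$.

*Step 3: condition on the exposed columns.* Condition on $U$, $A$, $g_1$ and all columns of $W_1$ outside $A$. Given $U$ and $A$, the law of those columns does not depend on $S'$. Hence $S'$ is still uniform in $A$.

The remaining matrix has independent rows $\mathcal N(h_i'\mathbf 1_{S'},C_{S',\gamma})$, where

$$h'=-\gamma W_1\mathbf 1_U/(1+\gamma k).$$

Since $\mathbb E\|W_1\mathbf 1_U\|^2\le n_0\mathbb E|U|\le s^2$, we get $\|h'\|\le\|W_1\mathbf 1_U\|/k=O_P(1)$. So the exposed columns give only a bounded hint.

Apply Lemma 5.5 again, at the cost of another constant factor. Then apply Lemma 5.4 with $t_2=\sqrt{2\log d}$, for which $q\le1/d$ and $p=d^{-o(1)}$. With probability tending to one, no element of $S'$ is exposed, and the new candidate set has size $N\ge n_0d^{c_1}$. Condition also on the columns outside this set, which are pure noise.

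*Step 4: conclude.* Outside an event of vanishing probability, what remains is exactly an instance $(S',W)$ of the spike problem $(N,k,n_0-2,\gamma)$, with $k=(1-o(1))s$. Since $\zeta<2\xi$ and $N\le d$, it satisfies (4.1) with a fixed constant $c_2>0$. Moreover,

$$X=X_0+X_1WX_2,$$

where $X_0,X_1,X_2$ and the response are determined by the variables we conditioned on. One product with $X$ or $X^\top$ therefore costs one product with $W$ or $W^\top$.

Suppose that, along a subsequence, the absolute cosine exceeds a fixed $\eta>0$ with probability bounded away from zero. The same then holds under the modified law, and hence for some choice of the conditioning variables outside the exceptional event. Fix that choice. For the normalized output $\widehat u$, on the event in question,

$$|\langle\widehat u,\mathbf 1_{S'}\rangle|\ge\eta\sqrt s-\sqrt{|U|}\ge\eta\sqrt k/2 .$$

Restricting $\widehat u$ to the candidate set and renormalizing gives nonvanishing correlation in the spike problem. As $N\ge d^{\xi/2}$, this contradicts Proposition 5.6 in case (a), with $c=\xi c_2/20$. In case (b), it contradicts Hypothesis 4.4. ∎

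## 6. Conclusions and Discussions

Under the sparse eigenvalue condition of [9], the oracle rate becomes attainable at $\lambda_*/\sqrt\rho$. It becomes attainable with few gradient evaluations at $\lambda_*/\rho$, where their number drops from polynomial to logarithmic.

Several questions remain. The bound for all polynomial-time algorithms is conditional, and it would be desirable to derive it from the planted clique conjecture. For $\xi<\zeta<2\xi$, our bounds do not determine the exact constant. We have not optimized the numerical constants in Theorem 4.1.

Our tuning uses $\sigma,\rho,\phi$, and it uses $s$ through $\lambda_*$. Replacing $\log(d/s)$ by $\log d$ removes the need for $s$, and sorted penalties [10] may do so without loss. Finally, when $r$ is too small for the cold start, we rely on the first stage of [9] and do not reduce its cost.

## Appendix A: Proofs of Statistical Theory

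### A.1. Key lemmas

*Proof of Lemma 5.1.* Let $M$ be symmetric, nonnegative on $m$-sparse vectors, and have diagonal at most $\phi$. Let $u$ be the average of $m$ independent copies of $\|h\|_1\operatorname{sign}(h_J)\mathbf 1_{\{J\}}$, where $\mathbb P(J=j)=|h_j|/\|h\|_1$. Then

$$0\le\mathbb E\,u^\top Mu\le(1-1/m)h^\top Mh+\phi\|h\|_1^2/m,$$

so $h^\top Mh\ge-\tau\|h\|_1^2$. Apply this to $\nabla^2\mathcal L-\rho I$ and $\phi I-\nabla^2\mathcal L$, and use Taylor's theorem. ∎

*Proof of Lemma 5.2.* We use induction on $t$. In both parts, we localize along a segment from $\bar\beta$, as in [9]. Note that $r\ge60\Delta_0/\mu$ and $\alpha\le1/2$.

*Initial pair.* Put $h=\beta_0-\bar\beta$. Convexity, (2.2) and the definition of $\Delta$ give

$$\begin{aligned}
0\le D_{\mathcal L}(\beta_0,\bar\beta)&\le\langle\nabla\mathcal L(\beta_0)-\nabla\mathcal L(\bar\beta),h\rangle\\
&\le\tfrac{\lambda_0}4\|h\|_1+\lambda_0(\|h_S\|_1-|h|_\circ)+\Delta\|h\|+\lambda|h|_\circ\\
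&\le\tfrac52\Delta_0\|h\|-\tfrac{\lambda_0}4|h|_\circ .
\end{aligned}\tag{A.1}$$

Thus $|h|_\circ\le20\sqrt s\|h\|$. For $\theta\in(0,1]$ with $\|\theta h\|\le r$, (5.1) and convexity yield

$$\tfrac\mu4\|\theta h\|^2\le D_{\mathcal L}(\bar\beta+\theta h,\bar\beta)\le\theta D_{\mathcal L}(\beta_0,\bar\beta)\le\tfrac52\Delta_0\|\theta h\| .$$

So $\|\theta h\|\le10\Delta_0/\mu<r$ for every such $\theta$, which forces $\|h\|\le10\Delta_0/\mu$. It follows that $\tau|h|_\circ\le400\tau s\lambda_0/\mu\le\nu_0/20$. By (A.1),

$$\Phi_0\le\tfrac52\Delta_0\|h\|+\tfrac\mu2\|h\|^2\le75\Delta_0^2/\mu .$$

*Induction step.* Suppose $(\beta,z)=(\beta_t,z_t)$ is $t$-regular, and write $x=x_t$, $w=w_t$. Define

$$F(u)=D_f(u,\bar\beta),\qquad \Lambda(u)=F(x)+\langle\nabla F(x),u-x\rangle,$$

$$G(u)=\langle\nabla f(\bar\beta),u-\bar\beta\rangle+\lambda_t(\|u\|_1-\|\bar\beta\|_1).$$

On $S$, use $|u_j|-|\bar\beta_j|\ge\operatorname{sign}(\bar\beta_j)(u_j-\bar\beta_j)$ and

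$$\nabla_jf(\bar\beta)+\lambda\operatorname{sign}(\bar\beta_j)=\nabla_j\mathcal L(\bar\beta)+\operatorname{sign}(\bar\beta_j)\big(\lambda-(1-\delta)\rho|\bar\beta_j|\big)_+ .$$

Off $S$, use $\nabla_jf(\bar\beta)=\nabla_j\mathcal L(\bar\beta)$. Together these give

$$G(u)\ge-\Delta_t\|u-\bar\beta\|+\nu_t|u|_\circ.\tag{A.2}$$

The point $z_{t+1}$ minimizes the $\mu$-strongly convex function $\psi(u)=\alpha(\Lambda+G)(u)+\frac\mu2\|u-w\|^2$. Hence

$$\psi(u)+\tfrac\mu2\|u-\bar\beta\|^2\le\psi(\bar\beta)\tag{A.3}$$

at $u=z_{t+1}$. By convexity, (A.3) holds on the whole segment from $\bar\beta$ to $z_{t+1}$. Let $u$ be the point of this segment farthest from $\bar\beta$ subject to

$$\|u-\bar\beta\|\le60\Delta_t/\mu,\qquad \tau\alpha|u|_\circ\le\nu_t/100.\tag{A.4}$$

Put $\beta'=(1-\alpha)\beta+\alpha u$. By (5.3), the points $\beta,x,\beta'$ lie in the ball. Since $\beta'-x=\alpha(u-w)$ and $\phi\alpha^2=\mu/2$, (5.1) gives

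$$\begin{aligned}
F(\beta')&\le(1-\alpha)\Lambda(\beta)+\alpha\Lambda(u)+\tfrac\mu2\|u-w\|^2+\tau\alpha^2|u-w|_\circ^2,\\
\Lambda(\beta)&\le F(\beta)+\tau|\beta-x|_\circ^2,\\
\Lambda(\bar\beta)&\le-\tfrac\mu2\|x-\bar\beta\|^2+\tau|x|_\circ^2 .
\end{aligned}$$

Combine these with (A.3) and $\|w-\bar\beta\|^2\le(1-\alpha)\|z-\bar\beta\|^2+\alpha\|x-\bar\beta\|^2$. We obtain

$$F(\beta')+\tfrac\mu2\|u-\bar\beta\|^2+\alpha G(u)\le(1-\alpha)\big\{F(\beta)+\tfrac\mu2\|z-\bar\beta\|^2\big\}+E,\tag{A.5}$$

where $E=\tau\{\alpha^2|u-w|_\circ^2+|\beta-x|_\circ^2+\alpha|x|_\circ^2\}$.

Write $a_1=|\beta|_\circ$, $a_2=\alpha|z|_\circ$ and $a_3=\alpha|u|_\circ$. Since $w=(z+\alpha\beta)/(1+\alpha)$,

$$\alpha|u-w|_\circ\le a_3+a_2+\alpha a_1,\qquad |\beta-x|_\circ\le\alpha a_1+a_2,\qquad |x|_\circ\le a_1+a_2 .$$

Each $\tau a_i$ is at most $\nu_t/100$, by (5.3) and (A.4). Therefore

$$E\le\tau(7\alpha a_1^2+7a_2^2+3a_3^2)\le\tfrac{\nu_t}{100}(7\alpha a_1+7a_2+3a_3).$$

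Insert this and (A.2) into (A.5), and use $|\beta'|_\circ\le(1-\alpha)a_1+a_3$ and $(1-\alpha)/4\ge0.07$. With (5.2) and (A.4), we get

$$\begin{aligned}
\Phi_{t+1}(\beta',u)&\le(1-\alpha)\Phi_t(\beta,z)+0.07\alpha\nu_ta_1+\alpha\Delta_t\|u-\bar\beta\|\\
&\le(1-0.65\alpha)\Phi_t(\beta,z)+60\alpha\Delta_t^2/\mu\\
&\le450(1-\alpha/2)\Delta_t^2/\mu\ \le\ 450\Delta_{t+1}^2/\mu .
\end{aligned}$$

The last step uses $\Delta_{t+1}\ge(1-\alpha/4)\Delta_t$. Also $\tau|\beta'|_\circ\le3\nu_t/200\le\nu_{t+1}/20$. Thus $(\beta',u)$ is $(t+1)$-regular.

By (5.3) at time $t+1$, both inequalities in (A.4) are strict. Hence $u=z_{t+1}$ and $\beta'=\beta_{t+1}$. ∎

### A.2. Proof of Corollary 4.2

If $V$ is sub-Gaussian with variance proxy $1$, then for $x>0$,

$$\mathbb E(|V|-x)_+^2\le\int_0^\infty4u\,e^{-(x+u)^2/2}\,du\le4x^{-2}e^{-x^2/2}.\tag{A.6}$$

The choice of $t$ gives $(1-\alpha/4)^t\lambda_0\sqrt s\le\sigma\sqrt{s/(n\ell)}$. It remains to bound $\Delta$, with $S=\operatorname{supp}(\beta^*)$.

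The $s_1$ weak coefficients contribute at most $\lambda\sqrt{s_1}$. Every other $j\in S$ satisfies

$$(1-\delta)\rho|\beta_j^*|\ge\lambda+\varepsilon\lambda_*/2.\tag{A.7}$$

For (a), take $\bar\beta=\beta^*$. By (A.7), the strong coefficients contribute nothing to the second term of $\Delta$. The oracle error is $O_P(\sigma\sqrt{s/n})$. By (A.6) with $x=\sqrt{2\ell}$, the expected squared excess noise is at most $2\sigma^2s/(n\ell)$.

For (b), take $\bar\beta=\widehat\beta^\circ$, so the oracle error is zero. The gradient is $-X^\top(I-\Pi)e/n$, where $\Pi$ projects onto the span of $X_S$. Its coordinates have variance proxy $\sigma^2/n$, so the same bound on the excess noise applies.

By (A.7), the entry for a strong coefficient is at most $(\rho|\widehat\beta_j^\circ-\beta_j^*|-\varepsilon\lambda_*/2)_+$. The variable $\rho(\widehat\beta_j^\circ-\beta_j^*)$ has variance proxy $\rho\sigma^2/n\le\sigma^2/n$. By (A.6), the expected sum of squares of these entries is at most $8\sigma^2s/(\varepsilon^2n\ell)$.

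In both cases, $\Delta\le2\lambda\sqrt s$ with probability tending to one, and Theorem 4.1 applies. ∎

### A.3. Proofs of Lemma 5.3 and Theorem 4.3

*Proof of Lemma 5.3.* The I-MMSE formula [12] states that the derivative of $I(V;\sqrt p\,V+z)$ in $p$ is half the minimum mean squared error for estimating $V$. Apply it conditionally on the other observation. If $\vartheta'$ is an independent draw from the posterior given $(Y_p,Y'_q)$, then

$$\partial_pI=\tfrac14\mathbb E\|B(\vartheta-\vartheta')\|^2\ge\tfrac14\mathbb E\|\vartheta-\vartheta'\|^2=\partial_qI,$$

because $\vartheta-\vartheta'$ is $2s$-sparse. Integrating along the segment from $(0,p)$ to $(p,0)$ gives $I(p,0)\ge I(0,p)$.

The same display gives $\partial_pI(p,0)\ge\mathfrak R/2$ for $p\le1$, since the Bayes risk decreases with $p$. Integrate this over $[p,1]$. ∎

*Proof of Theorem 4.3(a).* Put $\vartheta=\sqrt{n\rho}\,\beta^*/\sigma$ and $B=X/\sqrt{n\rho}$. Then $y/\sigma=Y_1$, and the columns of $B$ have squared norm at most $1/\rho$.

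For a Gaussian shift model with squared error loss, the minimax risk equals the supremum of the Bayes risks over finitely supported priors [16, Chapter 2]. So it suffices to bound $\mathfrak R$ uniformly over such priors and multiply by $\sigma^2/(n\rho)$.

Suppose the nonzero entries satisfy $|\vartheta_j|\ge(1+\varepsilon)\sqrt{2\ell}$. Take $\sqrt p=(1+\varepsilon/2)/(1+\varepsilon)$, so that $1-p\ge\varepsilon/4$. Round each $\vartheta_j$ independently and without bias to an adjacent integer $K_j$, leaving integers unchanged. With $H$ denoting entropy,

$$I(1,0)\le H(K)+I(\vartheta;Y_1\mid K)\le H(K)+\tfrac12\mathbb E\|B(\vartheta-K)\|^2\le H(K)+\frac{s}{8\rho}.$$

Also, $I(0,p)\ge I(K;Y'_p)=H(K)-H(K\mid Y'_p)$. By Lemma 5.3, it is enough to show that $H(K\mid Y_p')=O(s)$.

Write $Y'=Y_p'$. For any conditional probability mass functions $Q_j(\cdot\mid Y_j')$ on the integers,

$$H(K\mid Y')\le\sum_j\mathbb E[-\log Q_j(K_j\mid Y_j')].$$

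We choose $Q_j$ as follows.

- If $|Y_j'|\le\sqrt{2\ell}$, take $Q_j(k)\propto e^{-\ell|k|}$. The cost $-\log Q_j(K_j)$ is at most $3e^{-\ell}+\ell|K_j|$.
- Otherwise, take $Q_j(k)=\frac13\,2^{-|k-k_j|}$, where $k_j$ is an integer nearest to $Y_j'/\sqrt p$. The cost is at most $C(1+|z_j'|)$.

Condition on $\vartheta$. A zero coordinate has expected cost at most $Ce^{-\ell}=Cs/d$. A nonzero coordinate satisfies $\sqrt p|\vartheta_j|-\sqrt{2\ell}\ge\varepsilon|\vartheta_j|/4$, so its expected cost is at most

$$C+\ell|\vartheta_j|e^{-\varepsilon^2\vartheta_j^2/32}\le C+1$$

for large $\ell$. Summing gives $H(K\mid Y')=O(s)$, and hence $\mathfrak R\le Cs/(\varepsilon\rho)$.

For arbitrary $s$-sparse vectors, let $S=\operatorname{supp}(\vartheta)$ and write $I(p,0)=I(S;Y_p)+I(\vartheta;Y_p\mid S)$. The first term lies between $0$ and $s\log(ed/s)$. The second has derivative at most $s/(2p)$, by the I-MMSE formula and the risk of least squares on $S$. Lemma 5.3 gives

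$$(1-p)\mathfrak R\le2s\log(ed/s)+s\log(1/p).$$

Taking $p=1/\ell$ yields $\mathfrak R\le(2+o(1))s\ell$. ∎

*Proof of Theorem 4.3(b).* This is the usual block argument; compare [20]. Choose $\rho<\rho_1<\min\{1,(1+\varepsilon)\rho\}$. A matrix with independent $\mathcal N(0,\rho_1)$ entries lies in $\mathcal X(m)$ and has squared column norms at most $(1+\varepsilon)\rho n$, with probability tending to one. Fix such a matrix.

Take $s$ disjoint blocks of size $D=\lfloor d/s\rfloor$. Place the value $a=(1-\varepsilon)a_{\rm stat}$ at a uniform position in each block.

Consider one block and reveal all the others. Let $J$ be the true position, and let $R_j$ be the likelihood ratio of position $j$ against an empty block. Then

$$\log R_J\le(1-\varepsilon)\ell+O_P(\sqrt\ell).$$

The average $D^{-1}\sum_jR_j$ is the likelihood ratio of the mixture, so it is below $\eta$ with probability at most $\eta$. Thus the posterior probabilities $\pi_j=R_j/\sum_iR_i$ satisfy $\mathbb E\sum_j\pi_j^2=\mathbb E\pi_J\to0$.

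Put $v=\beta^*/\|\beta^*\|$. Jensen's inequality gives $\mathbb E\|\mathbb E[v\mid y]\|^2\to0$. Since $v\ge0$, any unit vector $\widehat u$ computed from $y$ satisfies

$$\mathbb E|\langle\widehat u,v\rangle|\le\mathbb E\big\langle|\widehat u|,\mathbb E[v\mid y]\big\rangle\to0 .$$

Averaging over the prior supplies a fixed $\beta^*$. ∎

### A.4. The Lasso and Remark 4.6

Let $m/s\to\infty$ and $X\in\mathcal X(m)$. Let $\widehat\beta$ be the Lasso at level $\lambda=\lambda_*/(1-\delta)$, and put $h=\widehat\beta-\beta^*$. The optimality conditions and (A.6) give

$$\|Xh\|^2/n\le(1+o_P(1))\lambda\sqrt s\,\|h\|-\delta\lambda|h|_\circ .$$

Thus $\|h\|_1=O_P(\sqrt s)\|h\|$, and Lemma 5.1 bounds the left side below by $(\rho-o_P(1))\|h\|^2$. Hence $\|h\|\le(1+o_P(1))\lambda\sqrt s/\rho$. Taking $\delta$ small gives the bound in Section 3.2.

Lemma 5.1 also gives $|u_j|\le\rho^{-1/2}(\|Xu\|/\sqrt n+\sqrt\tau\|u\|_1)$ for every $u$. By duality, there is $w_j$, computable by convex programming, with

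$$\|w_j\|\le\rho^{-1/2},\qquad \|X^\top w_j/\sqrt n-\mathbf 1_{\{j\}}\|_\infty\le\sqrt{\tau/\rho}.$$

Therefore

$$\widehat\beta_j+\langle w_j,y-X\widehat\beta\rangle/\sqrt n=\beta_j^*+\langle w_j,e\rangle/\sqrt n+O(\sqrt\tau\|h\|_1).$$

If $m/(s^2\log d)\to\infty$, the remainder is $o_P(\sigma/\sqrt n)$ uniformly in $j$. The Gaussian term has variance at most $\sigma^2/(n\rho)$.

Now hard-threshold at $(1+\varepsilon/2)a_{\rm stat}$, for $\beta^*\in\Theta((1+\varepsilon)a_{\rm stat})$. By the Gaussian tail bound, false selections and omissions together contribute $o_P(\sigma^2s/n)$ to the squared error. The correctly selected coordinates contribute $O_P(\sigma^2s/n)$.

## Appendix B: Proofs of Computational Theory

*Proof of Lemma 5.4.* Let $\pi$ be $\mathcal N(\omega,1)$ conditioned on $(-\infty,\omega+t]$. Comparing densities gives $(1-q)\pi\le\mathcal N(\omega,1)$ and $p\pi\le\mathcal N(0,1)$ as measures. So there are probability measures $\pi_1,\pi_0$ with

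$$\mathcal N(\omega,1)=(1-q)\pi+q\pi_1,\qquad \mathcal N(0,1)=p\pi+(1-p)\pi_0 .$$

Draw $g_j$ from $\pi$ on $A$, from $\pi_1$ on $U$, and from $\pi_0$ elsewhere. This gives $g$ the required law. The probability of $(U,A)$ is the same for every compatible $S$, which proves uniformity. ∎

*Proof of Lemma 5.5.* Choose $O$ with $Oh=(\|h\|,0,\dots,0)^\top$. The rows of $OZ$ are independent with covariance $C_{S,\gamma}$, and only the first can have nonzero mean. Replacing the covariance of that row by $I$ gives a density ratio of at most $(\det C_{S,\gamma})^{-1/2}=\sqrt{1+\gamma k}$. ∎

*Proof of Proposition 5.6.* Conditioning a Gaussian matrix on adaptive queries is a standard tool [25, 3, 7]. Our argument shows that, up to a few rounded scalars, the answers carry no more information than one bounded Gaussian hint about $S$.

Put

$$T=\lceil N^{c/10}\rceil+1,\qquad \eta^2=\frac{k}{nT^4},\qquad \theta=\frac{\gamma k}{1+\gamma k}.$$

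The rows of $W$ have covariance $I-\theta vv^\top$, and $\theta$ is bounded away from $1$. By (4.1), $n\ge k\ge N^c>T$ for large $N$.

By fixing its randomness, we may assume that the algorithm is deterministic. By adding queries and orthogonalizing, we may assume that it runs for $T$ rounds, asking for $Wu_t$ and then $W^\top w_t$ in round $t$. We may take both $(u_t)$ and $(w_t)$ orthonormal, with $\widehat u$ in the span of the $u_t$.

Put $o_t=\langle u_t,v\rangle$. Since $T\eta^2\to0$, it suffices to prove that $\max_t|o_t|\le\eta$ with probability tending to one.

*Step 1: the conditional laws.* Let $P_t$ and $Q_t$ project onto the orthogonal complements of $u_1,\dots,u_t$ and $w_1,\dots,w_t$, respectively. Define

$$c_t=\frac{\theta}{1-\theta\sum_{i\le t}o_i^2},\qquad h_t=\sum_{i\le t}o_iWu_i,\qquad b_t=-c_t\langle w_t,h_t\rangle .$$

Condition on $S$. Each query is a function of earlier answers, so the conditional law of $W$ is the same as for fixed queries. Gaussian regression within each row shows that the new parts of the answers have the conditional laws

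$$Q_{t-1}Wu_t\sim\mathcal N\big(-c_{t-1}o_tQ_{t-1}h_{t-1},\ (1-c_{t-1}o_t^2)Q_{t-1}\big),\tag{B.1}$$

$$P_tW^\top w_t\sim\mathcal N\big(b_tP_tv,\ P_t(I-c_tvv^\top)P_t\big).\tag{B.2}$$

The other parts of the answers are already known. On their ranges, both covariance matrices have eigenvalues in $[1-\theta,1]$.

*Step 2: a reference law.* Form a record of the interaction. Just before the answer (B.1), insert a label $\widehat o_t$. Just before (B.2), insert a label $\widehat b_t$. These are $o_t$ and $b_t$ rounded toward zero to multiples of $N^{-10}$. If $|o_t|>\eta$ or $|b_t|>\sqrt{k/T}$, the corresponding label is instead "stop", and the record ends. Let $\mathbb P$ be the joint law of $S$ and this record.

Define a second law $\widetilde{\mathbb P}$, with the same prior on $S$ and the same query rule, as follows.

- Each label is independent and uniform on its finite alphabet, which includes "stop".
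- The answer (B.1) is drawn with every $o_i$ replaced by $\widehat o_i$, including inside $c_{t-1}$ and $h_{t-1}$.
- The answer (B.2) is drawn from $\mathcal N(\widehat b_tP_tv,P_t)$.

We bound the Kullback–Leibler divergence by the chain rule. Each label contributes $O(\log N)$.

In (B.1), the two means differ by $O(TN^{-10}\|W\|_F)$, and the scalar variances differ by $O(TN^{-10})$. Since $\mathbb E\|W\|_F^2\le nN$, the expected contribution is $O(1)$.

In (B.2), the means differ by at most $N^{-10}$. The covariances differ in a single eigenvalue, which lies in $[1-\theta,1]$. This also contributes $O(1)$. Therefore

$$\mathrm{KL}(\mathbb P\,\|\,\widetilde{\mathbb P})=O(T\log N).\tag{B.3}$$

*Step 3: overlaps under the reference law.* Under $\widetilde{\mathbb P}$, the record depends on $S$ only through the draws $\mathcal N(\widehat b_tP_tv,P_t)$, with $|\widehat b_t|\le\sqrt{k/T}$. Each can be generated from a fresh copy of $\mathcal N(\sqrt{k/T}\,v,I)$ by scaling, adding noise and projecting. By sufficiency, all $T$ copies can be generated from a single $g\sim\mathcal N(\mathbf 1_S,I)$.

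Thus every query $u=u_t$ is a function of $g$ and independent randomness. Apply Lemma 5.4 with $\omega=1$ and threshold $\sqrt{2\log N}$, so that $q\le1/N$ and $p=N^{-o(1)}$. Put

$$x=\eta^2k/9\ge N^c/(9T^4).$$

Since $x\le k\le N^{1-c}$, binomial tail bounds give, for large $N$,

$$\widetilde{\mathbb P}(|U|>x)\le(k/N)^x\le e^{-x},\qquad \widetilde{\mathbb P}(|A|<pN/4)\le e^{-pN/16}\le e^{-x}.$$

Outside these events, $\sum_{j\in U}|u_j|\le\sqrt x$. Given $(U,A,u)$, the sum $\sum_{j\in S\setminus U}|u_j|$ has mean at most $k/\sqrt{|A|}$. This is at most $\sqrt x$, because $36nT^4\le pN$ for large $N$.

The indicators of a uniform subset of fixed size are negatively associated [14], so Hoeffding's inequality applies to this sum. As $\|u\|=1$, the sum exceeds its mean by $\sqrt x$ with probability at most $e^{-2x}$. We conclude that

$$|\langle u,v\rangle|\le3\sqrt{x/k}=\eta$$

except with probability $3e^{-x}$.

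Let $\mathcal B$ be the event that some query $u_t$ chosen before the record ends has $|o_t|>\eta$. It is determined by $S$ and the record, and $\widetilde{\mathbb P}(\mathcal B)\le3Te^{-x}$. By (B.3) and data processing,

$$\mathbb P(\mathcal B)\le\frac{\mathrm{KL}(\mathbb P\,\|\,\widetilde{\mathbb P})+\log2}{\log\{1/\widetilde{\mathbb P}(\mathcal B)\}}=O\Big(\frac{T^5\log N}{N^c}\Big)\to0 .$$

*Step 4: the other stopping condition.* We now work under $\mathbb P$. Let $\mathcal E_t$ be the event that the record continues past the label $\widehat o_t$. By (B.1),

$$Q_{t-1}h_t=(1-c_{t-1}o_t^2)Q_{t-1}h_{t-1}+o_tV_t,$$

where $V_t$ is conditionally centered with conditional second moment at most $n$. The events $\mathcal E_t$ decrease, $\mathcal E_t$ is determined before $V_t$ is drawn, and $|o_t|\le\eta$ on $\mathcal E_t$. Induction therefore gives

$$\mathbb E\big[\|Q_{t-1}h_t\|^2\,\mathbf 1_{\mathcal E_t}\big]\le tn\eta^2 .$$

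Since $w_t=Q_{t-1}w_t$, we have $|b_t|\le\|Q_{t-1}h_t\|/(1-\theta)$. By Markov's inequality, the probability that the record stops because of some $b_t$ is

$$O\Big(\sum_{t\le T}\frac{tn\eta^2}{k/T}\Big)=O(1/T).$$

Thus, with probability tending to one, the record never stops. On that event, $\max_t|o_t|\le\eta$, as required. ∎
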